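\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newenvironment{pf}{\noindent\textbf{Proof:}}{\mbox{}\nolinebreak\hfill$\Box$\medbreak\par}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}

\title{On flag uniformization of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study discrete representations of $(p,q,\infty)$-triangle groups
  into $SL(3,\R)$ through their action on the manifold of flags in the
  real projective plane. For all odd $p,q\geq 3$ we find one whose
  manifold at infinity is closed and hyperbolic, and we identify that
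  manifold as an explicit surgery on a chain link with six components.
  To our knowledge, these are the first closed hyperbolic 3-manifolds
  shown to carry a flag structure. The link complement itself is
  uniformized with cyclic unipotent peripheral holonomy.
\end{abstract}

\maketitle

\section{Introduction}

Little is known about which closed 3-manifolds carry a \emph{flag
structure}, i.e. an atlas with values in
$$
X=\{(x,\ell)\in\RP^2\times(\RP^2)^*\ :\ x\in\ell\}
$$
and transition maps in $G=PGL(3,\R)=SL(3,\R)$. Flag structures and
spherical CR structures are close relatives, since they correspond to the
two non-compact real forms of $SL(3,\C)$.

Some examples come for free. The space $X$ is the quotient of $S^3$ by the
quaternion group, the Heisenberg group and $SL(2,\R)$ have open orbits in
$X$, and the projectivized tangent bundle of a real projective surface has
a natural flag structure. Barbot~\cite{barbot1},~\cite{barbot2} obtained
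further structures on circle bundles by deforming surface groups. The closed
manifolds that arise in these ways are Seifert fibered. Other closed
examples come from Schottky groups, see~\cite{barbot2},~\cite{mionmouton},
and from the surgery of Falbel and Mion-Mouton~\cite{falbelmionmouton}.

In CR geometry, hyperbolic examples have been available since Schwartz
uniformized a closed hyperbolic 3-manifold~\cite{schwartz}. Many more have
been found since, see for
instance~\cite{schwartzbook},~\cite{derauxfalbel},~\cite{deraux}, and the
recent work on chain links in~\cite{maxie},~\cite{maxiexu},~\cite{quijas}.
In flag geometry, the closest result we are aware of is due to Falbel and
Thebaldi~\cite{falbelthebaldi}, who glued tetrahedra to get a structure with
unipotent boundary holonomy on a cusped hyperbolic manifold. As far as we
know, the following has remained open.\\

\noindent{\bf Question:} Does any closed hyperbolic 3-manifold carry a flag
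structure?\\

We answer this question affirmatively, with structures that are quotients of
domains in $X$. In order to state the result we need some terminology. We
write $\alpha(x)$ for the circle of flags with point $x$, and $\beta(\ell)$
for the circle of flags with line $\ell$. The \emph{bouquet} of a flag
$f=(x,\ell)$ is $B_f=\alpha(x)\cup\beta(\ell)$.

\begin{dfn}
  A flag $(x,\ell)$ is a {\bf limit flag} of a discrete group
  $\Gamma\subset G$ if there are $\gamma_n\in\Gamma$ such that
  $\gamma_n/\|\gamma_n\|$ converges to a matrix of rank one with image $x$,
  and the same holds in the dual representation with image $\ell$. We denote
  by $\Omega_\Gamma$ the complement in $X$ of the bouquets of all limit
  flags.
\end{dfn}

For Anosov subgroups, $\Omega_\Gamma$ is the usual domain of discontinuity,
see~\cite{barbot2},~\cite{gw},~\cite{klp}.

\begin{dfn}
  Suppose $\Omega_\Gamma$ is open and $\Gamma$ acts on it freely and
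  properly. We then call $\Gamma\backslash\Omega_\Gamma$ the {\bf manifold
  at infinity} of $\Gamma$, and say that $\Gamma$ gives a {\bf flag
  uniformization} of that manifold.
\end{dfn}

Let $L\subset S^3$ be the minimally twisted chain link with six components
(see section~\ref{sec:chain}). For $p$ odd, put $r_p=p/(p-2)$. Let $M(p,q)$
be the result of Dehn surgery on $L$ with coefficients
\begin{equation}\label{eq:slopes}
  (\,r_p,\ r_q,\ -r_p,\ r_q,\ r_p,\ -r_q\,),
\end{equation}
listed in cyclic order along the chain. We allow $p$ or $q$ to be $\infty$,
in which case the three corresponding components are removed and left
unfilled, and $\Z/\infty$ stands for $\Z$.

\begin{thm}\label{thm:main}
  Let $p,q\in\{3,5,7,\dots\}\cup\{\infty\}$. Then $M(p,q)$ is a hyperbolic
  3-manifold of finite volume, and it admits a flag uniformization by a
  group $\Gamma\simeq\Z/p*\Z/q$.
  \begin{enumerate}
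  \item If $p$ and $q$ are finite, then $M(p,q)$ is closed and $\Gamma$ is
    Anosov.
  \item Otherwise, the holonomy maps every peripheral subgroup onto an
    infinite cyclic group of unipotent matrices.
  \end{enumerate}
\end{thm}

The simplest closed example is the integral surgery $(3,3,-3,3,3,-3)$ on
$L$. At the other extreme, $M(\infty,\infty)$ is the complement of $L$.

\begin{cor}\label{cor:many}
  \begin{enumerate}
  \item The closed hyperbolic 3-manifolds that admit a flag uniformization
    fall into infinitely many commensurability classes.
  \item For every $k\geq2$, there is a non-empty open set of Anosov
    representations of the free group of rank $k$ into $SL(3,\R)$ whose
    manifold at infinity is closed and hyperbolic.
  \end{enumerate}
\end{cor}

The form of our holonomy groups is suggested by Deraux's paper~\cite{deraux}. He observed that the
holonomy of several CR uniformizations factors through a Dehn filling, and
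then through a triangle group, in such a way that each peripheral subgroup
collapses to a cyclic unipotent group. He also showed that finding a
discrete representation of this kind does not tell us which manifold is
uniformized. Our examples have similar features, for the other real
form. Our representation of $\pi_1(S^3\setminus L)$ kills the six
longitudes, and sends the meridians to conjugates of two unipotent matrices
or their inverses. Replacing these matrices by rotations of orders $p$ and
$q$ gives the rotation triangle group $\Z/p*\Z/q$ of type $(p,q,\infty)$,
and fills the cusps, much as in Schwartz's surgery
theorem~\cite{schwartzbook}.

The groups themselves cannot be borrowed from the CR setting, because a
torsion-free Anosov subgroup of $SL(3,\R)$ is a free group or a surface
group~\cite{canarytsouvkas}. What helps us is that the Klein combination of
two groups, which produces a connected sum in CR geometry, here glues two
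manifolds along a surface of genus two. This gluing is not new; it underlies
the Schottky examples and the surgery of~\cite{falbelmionmouton}. Our
contribution is the choice of the two pieces, and the determination of the
resulting topology. Each generator of $\Gamma$ preserves a conic, and that
conic singles out three curves on the surface, which are the only ones to
bound essential annuli on the corresponding side. If both generators
preserve the same conic, the annuli close up into tori. We use two conics
that are tangent at two points and have disjoint interiors. The six curves
then form a chain, and no annulus can be continued across the surface.

Section~\ref{sec:chain} is purely topological, and shows that $M(p,q)$ is
hyperbolic. The groups are defined in section~\ref{sec:flags}, and their
manifolds at infinity are identified in section~\ref{sec:infinity}. No
computer calculation is needed.

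\section{Dehn fillings of the chain link}\label{sec:chain}

\subsection{The link and a Heegaard surface}

Let $P\subset S^2\subset S^3$ be the complement of three disjoint open round
disks, with boundary circles $\partial_1P,\partial_2P,\partial_3P$. Choose
disjoint arcs $\delta_1,\delta_2,\delta_3$ in $P$, where $\delta_j$ joins
the two circles other than $\partial_jP$. Thicken $P$ to a handlebody
$V=P\times[-1,1]$, let $\Sigma=\partial V$, and let $V'$ be the
complementary handlebody. Consider the curves
$$
c_j=\partial_jP\times\{0\},\qquad d_j=\partial(\delta_j\times[-1,1]).
$$
The $d_j$ bound disks that cut $V$ into two balls, and the $c_j$ bound disks
that cut $V'$ into two balls. Moreover
\begin{equation}\label{eq:chain}
  c_i\cap d_j \textrm{ is one transverse point if } i\neq j,
  \textrm{ and is empty if } i=j.
\end{equation}
The link $L$ is obtained by pushing the $c_j$ into $V$ and the $d_j$ into
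$V'$. Its components are listed in the order
\begin{equation}\label{eq:order}
  c_1,\ d_2,\ c_3,\ d_1,\ c_2,\ d_3,
\end{equation}
and their preferred longitudes are the original curves on $\Sigma$.

The reflection in $S^2$ preserves each component of $L$, so changing all the
signs in~\eqref{eq:slopes} does not change the unoriented manifold. The six
curves cut $\Sigma$ into four hexagons, and shifting~\eqref{eq:order} by
three steps is induced by a homeomorphism of $\Sigma$. It exchanges $c_j$
and $d_j$, hence extends to a homeomorphism exchanging $V$ and $V'$. In
particular, what we prove for $V$ will also hold for $V'$.

\subsection{Hyperbolicity}

In this section we remove open tubular neighborhoods of the unfilled
components, so that all manifolds are compact. Let $Y$ be the part of
$M(p,q)$ that comes from $V$. It is the union of a copy of $P\times[-1,1]$
and three pieces $W_j$, attached along the annuli
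$K_j=\partial_jP\times[-1,1]$. When $p=\infty$, $W_j$ is a thickened torus.
Otherwise it is a solid torus whose meridian has intersection number $\pm p$
with $c_j$, and $Y$ is a book of $I$-bundles in the sense
of~\cite{cullershalen}. Since $p\geq3$, in both cases we have:
\begin{itemize}
\item[($*$)] no disk properly embedded in $W_j$ has a boundary whose
  algebraic intersection with $c_j$ is $\pm1$ or $\pm2$.
\end{itemize}

\begin{prop}\label{prop:book}
  \begin{enumerate}
  \item $Y$ is irreducible, and $\Sigma$ is incompressible in $Y$.
  \item Let $F\subset Y$ be an incompressible annulus with
    $\partial F\subset\Sigma$, which is not parallel into $\Sigma$. Then
    each component of $\partial F$ is isotopic in $\Sigma$ to one of the
    $c_j$.
  \item Every incompressible torus in $Y$ is parallel to a boundary torus.
  \end{enumerate}
\end{prop}

\begin{pf}
  Write $K=K_1\cup K_2\cup K_3$. The four pieces are irreducible and the
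  $K_j$ are $\pi_1$-injective in them, so $Y$ is irreducible and $K$ is
  incompressible. Observe also that
  \begin{itemize}
  \item[($**$)] no disk in one of the pieces is bounded by a spanning arc of
    $K$ together with an arc in $\Sigma$.
  \end{itemize}
  In $W_j$ this follows from ($*$). In $P\times[-1,1]$, it holds because the
  ends of a spanning arc lie in different components of $P\times\{\pm1\}$.

  (1) Suppose $\Sigma$ has a compressing disk, and choose one, $F$, for
  which $F\cap K$ has as few components as possible. Cutting and pasting
  along an innermost circle or an outermost arc of $K$ shows that $F\cap K$
  consists of spanning arcs of $K$. An arc that is outermost in $F$ would
  contradict ($**$), so $F$ misses $K$. This is impossible, since the
  components of $\Sigma\setminus K$ are $\pi_1$-injective in the pieces.

  (2) By (1), $F$ is boundary incompressible. Isotope $F$ so that
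  $\partial F$ meets $\partial K$ minimally, and remove the contractible
  circles of $F\cap K$. Suppose some arc of $F\cap K$ does not span $K$, and
  take one that is outermost in $K$. By boundary incompressibility it does
  not span $F$ either. It is then homotopic, relative to its ends, to an arc
  of $\partial F$ and to an arc of $\partial K$. By (1) these two arcs are
  homotopic in $\Sigma$, which contradicts minimality.

  Hence all the arcs span $K$, and by ($**$) they also span $F$. If there
  are any, they cut $F$ into rectangles, one of which lies in some $W_j$.
  Two sides of that rectangle span $K_j$, and by minimality the other two
  span the annulus $W_j\cap\Sigma$. Its boundary has algebraic intersection
  $\pm2$ with $c_j$, contrary to ($*$). Therefore $\partial F$ misses
  $\partial K$. The claim follows, since an essential simple closed curve in
  an annulus or a pair of pants is parallel to the boundary.

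  (3) Isotope the torus to meet $K$ minimally. If the intersection is not
  empty, the torus contains an incompressible annulus in $P\times[-1,1]$
  bounded by two core curves of $K$. These are homotopic, so they lie in the
  same $K_j$. The annulus then cuts off a solid torus from the handlebody
  $P\times[-1,1]$, and it is parallel into $K_j$ because $\partial_jP$ is
  not a proper power in $\pi_1(P)$. This contradicts minimality. So the
  torus lies in one piece, which can only be a thickened torus.
\end{pf}

\begin{thm}\label{thm:hyperbolic}
  For $p,q$ as in Theorem~\ref{thm:main}, the interior of $M(p,q)$ has a
  complete hyperbolic metric of finite volume.
\end{thm}

\begin{pf}
  Proposition~\ref{prop:book} applies to both sides of $\Sigma$, with the
  $d_j$ in place of the $c_j$ on the second side. Hence $M(p,q)$ is
  irreducible and $\Sigma$ is incompressible in it.

  Isotope an incompressible torus to meet $\Sigma$ minimally. If it does
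  meet $\Sigma$, it is cut into incompressible annuli, none of which is
  parallel into $\Sigma$. A curve of intersection is then isotopic to some
  $c_i$ and also to some $d_j$. But $d_j$ can be made disjoint from all the
  $d_k$, whereas $c_i$ cannot, by~\eqref{eq:chain}. So the torus misses
  $\Sigma$, and it is boundary parallel.

  If $M(p,q)$ were Seifert fibered, the genus two surface $\Sigma$ would be
  isotopic to a horizontal surface, and $Y$ would be an $I$-bundle over a
  closed surface of Euler characteristic $-1$. The boundaries of its
  vertical annuli would give infinitely many isotopy classes of curves in
  $\Sigma$, contradicting Proposition~\ref{prop:book}(2).

  We conclude by Thurston's hyperbolization theorem~\cite{thurston}: a
  compact orientable Haken manifold with empty or toral boundary, which is
  not Seifert fibered and in which every incompressible torus is boundary
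  parallel, is hyperbolic of finite volume.
\end{pf}

\section{Flag geometry and triangle groups}\label{sec:flags}

In this section we find the surface $\Sigma$ and its six curves inside $X$.
We use homogeneous coordinates $x=[x_1:x_2:x_3]$ and
$\ell=[\ell_1:\ell_2:\ell_3]$, with incidence relation $\sum x_i\ell_i=0$.
We fix an orientation of $X$; it is preserved by the connected group $G$.
The following elements of $G$ will be used throughout:
$$
a_t=\begin{pmatrix}e^t&0&0\\0&1&0\\0&0&e^{-t}\end{pmatrix},\quad
u_\tau=\begin{pmatrix}1&\sqrt2\,\tau&\tau^2\\0&1&\sqrt2\,\tau\\0&0&1\end{pmatrix},
$$
$$
J=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix},\quad
w=\begin{pmatrix}0&0&1\\0&1&0\\-1&0&0\end{pmatrix}.
$$
Note that both $J$ and $w$ conjugate $a_t$ to $a_{-t}$.

\subsection{The diagonal flow}

Let $\xi_+=[1:0:0]$ and $\xi_-=[0:0:1]$, and let $B_\pm$ be the bouquets of
the flags $f_+=(\xi_+,\{x_3=0\})$ and $f_-=(\xi_-,\{x_1=0\})$. Define
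$$
h(x,\ell)=\frac{x_1^2-x_3^2}{x_1^2+x_2^2+x_3^2}
         +\frac{\ell_3^2-\ell_1^2}{\ell_1^2+\ell_2^2+\ell_3^2},
$$
and put $\Sigma=\{h=0\}$, $N_\pm=\{\pm h\geq0\}$. Both $J$ and $w$ change
the sign of $h$, so they preserve $\Sigma$ and exchange $N_+$ and $N_-$. The
next statement is an explicit form of the known dynamics of a diagonal
matrix on $X$, see~\cite{barbot2},~\cite{mionmouton}.

\begin{prop}\label{prop:flow}
  $\Sigma$ is a closed orientable surface of genus two, and
  $(v,t)\mapsto a_tv$ is a diffeomorphism from $\Sigma\times\R$ to
  $X\setminus(B_+\cup B_-)$. The sets $a_tN_+$ are compact neighborhoods of
  $B_+$, and they decrease to $B_+$ as $t\to+\infty$.
\end{prop}

\begin{pf}
  The derivative of the first term of $h$ along the flow is twice the
  variance of the weights $(1,0,-1)$ for the probabilities $x_i^2/|x|^2$,
  and similarly for the second term. So the derivative of $h$ is positive,
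  except at the six coordinate flags. Three of these lie in $B_+$, where
  $h\geq1$, and three lie in $B_-$, where $h\leq-1$.

  Every orbit converges to a coordinate flag as $t\to+\infty$, and the limit
  has point $\xi_-$ (resp. line $\{x_1=0\}$) only if the whole orbit does.
  Hence the limit lies in $B_+$ for all orbits outside $B_-$. The symmetric
  statement holds as $t\to-\infty$. It follows that each orbit outside
  $B_+\cup B_-$ crosses $\Sigma$ exactly once, transversally, and that
  $a_tN_+=B_+\cup(\Sigma\times[t,\infty))$.

  The surface $\Sigma$ is two-sided, and it is connected since
  $X\setminus(B_+\cup B_-)$ is. For $t\geq 0$ the sets $a_tN_+$ are
  deformation retracts of $N_+$, so by continuity of \v{C}ech cohomology,
  $N_+$ has the cohomology of $B_+$. Thus $\chi(\Sigma)=2\chi(N_+)=-2$.
\end{pf}

\subsection{Conics}

Let $C$ be the conic $x_2^2=2x_1x_3$, let $D$ be the open disk it bounds,
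and write $\perp$ for the polarity of $C$. The identity component
$H\simeq PSL(2,\R)$ of the stabilizer of $C$ contains $a_t$, $u_\tau$ and
$J$. Parametrizing $C$ by $[z^2:\sqrt2\,z:1]$, we identify $\overline D$
with the closed upper half plane, in such a way that
$$
a_t(z)=e^tz,\qquad u_\tau(z)=z+\tau,\qquad J(z)=-1/z.
$$
Then $\xi_+=\infty$, $\xi_-=0$, and $o=[1:0:1]$ corresponds to $i$. For
$\xi\in C$ we write $B_\xi$ for the bouquet of $(\xi,\xi^\perp)$. These
bouquets are pairwise disjoint, and $B_{\xi_\pm}=B_\pm$. The complement of
their union consists of the three familiar open orbits of $H$,
$$
O_1=\{x\in D\},\quad O_2=\{\ell\cap\overline D=\emptyset\},\quad
O_3=\{x\notin\overline D,\ \ell\cap D\neq\emptyset\}.
$$

\begin{prop}\label{prop:projection}
  There is a continuous $H$-equivariant map $\pi:X\to\overline D$ such that
  $\pi^{-1}(\xi)=B_\xi$ for all $\xi\in C$. Each restriction
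  $\pi:O_j\to D$ is equivariantly isomorphic to the bundle $PTD\to D$ of
  tangent lines to the hyperbolic plane.
\end{prop}

\begin{pf}
  Say that $y\in\overline D$ is related to $(x,\ell)$ if
  $$
  x=y,\qquad\textrm{or}\qquad \ell=y^\perp,\qquad\textrm{or}\qquad
  (x\in y^\perp\textrm{ and }y\in\ell).
  $$
  For $y\in C$ this says exactly that $(x,\ell)\in B_y$. For $y\in D$, the
  three conditions place the flag in $O_1$, $O_2$, $O_3$ respectively.
  Conversely, a flag in one of these sets is related to exactly one point,
  namely $x$, $\ell^\perp$ or $\ell\cap x^\perp$. So the relation is the
  graph of a map $\pi$. That graph is closed in the compact space
  $X\times\overline D$, so $\pi$ is continuous. The isomorphisms with $PTD$
  are obtained by recording the line $\ell$, $x^\perp$ or $\ell$ through
  $y$, respectively.
\end{pf}

Let $\lambda=o^\perp=\{x_1+x_3=0\}$. The fiber $\pi^{-1}(o)$ consists of the
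three circles
$$
c_1=\alpha(o),\qquad c_2=\beta(\lambda),\qquad
c_3=\{(x,\ell):x\in\lambda,\ o\in\ell\}.
$$
We put $d_j=w(c_j)$. These are the analogous circles for the second conic
$w(C)=\{x_2^2=-2x_1x_3\}$, and they are given by the same formulas with
$o'=[1:0:-1]$ and $\lambda'=\{x_1=x_3\}$ in place of $o$ and $\lambda$. Note
that $w(d_j)=c_j$.

\begin{prop}\label{prop:curves}
  The six curves lie in $\Sigma$ and satisfy~\eqref{eq:chain}. The $c_j$ cut
  $\Sigma$ into two pairs of pants $P_1$ and $P_2$, and in
  $X\setminus(B_+\cup B_-)=\Sigma\times\R$ we have
  \begin{equation}\label{eq:pages}
    \{\re\pi\geq0\}=P_1\times\R,\qquad \{\re\pi\leq0\}=P_2\times\R.
  \end{equation}
  The involution $J$ exchanges $P_1$ and $P_2$, fixes the $c_j$ pointwise,
  and preserves each $d_j$.
\end{prop}

\begin{pf}
  On all six curves we have $x_1^2=x_3^2$ and $\ell_1^2=\ell_3^2$, so $h=0$.
  Let $e=[0:1:0]=\lambda\cap\lambda'$, and let $k=\{x_2=0\}$ be the line
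  through $o$ and $o'$. Since $o\in\lambda'$, $o'\in\lambda$ and
  $e\notin k$, the intersections $c_i\cap d_j$ are as follows.
  $$
  \begin{array}{c|ccc}
        & d_1 & d_2 & d_3\\ \hline
    c_1 & \emptyset & (o,\lambda') & (o,k)\\
    c_2 & (o',\lambda) & \emptyset & (e,\lambda)\\
    c_3 & (o',k) & (e,\lambda') & \emptyset
  \end{array}
  $$
  Along the curves of index 1 only $\ell$ moves, along those of index 2 only
  $x$ moves, and along those of index 3 both move with non-zero speed. So
  the intersections are transverse in $\Sigma$, which
  proves~\eqref{eq:chain}.

  In particular the $c_j$ are non-separating and pairwise non-isotopic, so
  they cut $\Sigma$ into two pairs of pants, each bounded by all three
  curves. The two sets on the left hand sides of~\eqref{eq:pages} are closed
  and invariant under the flow, they are exchanged by $J$, they cover
  $\Sigma\times\R$, and they meet exactly in
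  $(c_1\cup c_2\cup c_3)\times\R$. This gives~\eqref{eq:pages}. Finally, $J$
  is the half-turn about $o$, so it fixes every tangent line at $o$; and it
  preserves $o'$ and $\lambda'$.
\end{pf}

Thus $J$ presents $\Sigma$ as the double of $P_1$, and $d_j$ as the double
of the arc $\delta_j=d_j\cap P_1$. From now on we identify $\Sigma$ and its
six curves with those of section~\ref{sec:chain}. Under this identification
$V=P_1\times[-1,1]$, a point $v\in P_1$ corresponds to $(v,1)$, a point
$v\in P_2$ corresponds to $(Jv,-1)$, and the vertical annuli are collars
inserted along the $c_j$.

\subsection{The triangle groups}

For $p\in\{3,5,\dots\}\cup\{\infty\}$, let $\tau=2\cos(\pi/p)$ and
$$
R_p=Ju_\tau,\qquad R_p(z)=\frac{-1}{z+\tau}.
$$
This is the usual generator of a Hecke group. It is a rotation of angle
$2\pi/p$ if $p$ is finite, and it is unipotent if $p=\infty$. We denote its
fixed point in $\overline D$ by $m$. The points $R_p^k(\infty)$ are the
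vertices of a regular ideal $p$-gon $\Delta\subset D$, and $-\tau,\infty,0$
are consecutive vertices. The group $\langle R_p\rangle$ permutes the sides
of $\Delta$ simply transitively.

Put $X_p=X$ if $p$ is finite, and $X_\infty=X\setminus B_m$. Then
$\langle R_p\rangle$ acts freely and properly on $X_p$. Indeed it does so on
$\overline D\setminus\{m\}$, and a non-trivial rotation of odd order fixes
no tangent line.

\begin{dfn}\label{dfn:group}
  For $t>0$, let $\Gamma$ be the group generated by
  $$
  E_1=a_{-t}\langle R_p\rangle a_t\qquad\textrm{and}\qquad
  E_2=w\,a_{-t}\langle R_q\rangle a_t\,w^{-1}.
  $$
\end{dfn}

We will show that $\Gamma$ has the properties stated in
Theorem~\ref{thm:main} as soon as $t$ is large enough, depending on $p$ and
$q$.

\section{The manifold at infinity}\label{sec:infinity}

\subsection{The domain of discontinuity}

By Propositions~\ref{prop:flow} and~\ref{prop:projection}, the compact sets
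$\pi(a_tN_+)$ shrink to $\xi_+\neq m$. So for large $t$, the translates of
$a_tN_+$ under $\langle R_p\rangle$ are pairwise disjoint, and they form a
locally finite family in $X_p$. The set
$$
Z(p)=X_p\setminus\bigcup_k R_p^k(\inter a_tN_+)
$$
is then a 3-manifold, bounded by the translates of $a_t\Sigma$. We assume
that the same holds for $q$, and we define
$$
Z_1=a_{-t}Z(p)\subset N_-,\qquad Z_2=wa_{-t}Z(q)\subset N_+,\qquad
\Omega=\Gamma\cdot(Z_1\cup Z_2).
$$

\begin{prop}\label{prop:klein}
  The group $\Gamma$ is discrete and equal to the free product $E_1*E_2$.
  The set $\Omega$ is open, $\Gamma$ acts on it freely and properly, and
  $$
  \Gamma\backslash\Omega=(E_1\backslash Z_1)\cup_\Sigma(E_2\backslash Z_2).
  $$
\end{prop}

\begin{pf}
  This is Klein's combination argument. We have
  \begin{equation}\label{eq:pingpong}
    gN_+\subset\inter N_-\quad(1\neq g\in E_1),\qquad
    gN_-\subset\inter N_+\quad(1\neq g\in E_2).
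  \end{equation}
  To the vertex $\gamma E_i$ of the Bass-Serre tree of $E_1*E_2$, associate
  the tile $\gamma Z_i$. The neighbors of $Z_1$ are the tiles
  $gZ_2\subset gN_+$ for $g\in E_1$, and $gZ_2$ meets $Z_1$ exactly along
  $g\Sigma$, from the other side. By~\eqref{eq:pingpong} and induction, each
  tile at distance at least two from $Z_1$ lies in the interior of one of
  the $gN_+$, so it misses $Z_1$. The same holds for $Z_2$.

  Hence every point of $\Omega$ has a neighborhood in $X$ that is covered by
  one tile or by two adjacent tiles, and meets no other. Since $E_i$ acts
  freely and properly on $Z_i$, the abstract free product acts freely and
  properly on $\Omega$. All the statements follow.
\end{pf}

\begin{prop}\label{prop:limit}
  For $t$ large enough, $\Omega=\Omega_\Gamma$. If moreover $p$ and $q$ are
  finite, then $\Gamma$ is Anosov.
\end{prop}

\begin{pf}
  Let $(x,\ell)$ be a limit flag, given by a sequence $\gamma_n$. Since
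  $\Omega$ is open and contains $c_1$, it contains $\alpha(x')$ for all $x'$
  near $o$. Choose such a point outside the kernel of the limit matrix. Then
  $\gamma_n\alpha(x')$ converges to $\alpha(x)$, so $\alpha(x)$ misses
  $\Omega$ by properness. The same argument with $c_2$ applies to
  $\beta(\ell)$. Hence $\Omega\subset\Omega_\Gamma$.

  For the other inclusion, let $\mathcal R$ be the set of non-trivial powers
  of $R_p$ and $R_q$, and let $b\subset\RP^2$ be a closed ball centered at
  $\xi_+$. If $b$ is small, the elements of $\mathcal R$ are uniformly
  Lipschitz on $b$, and they send $b$ into a fixed compact set disjoint from
  $\xi_+^\perp=\{x_3=0\}$. Indeed, each of them sends $\xi_+$ to another
  point of $C$; and $R_\infty^k/\|R_\infty^k\|$ converges as
  $k\to\pm\infty$ to a matrix with image $m\notin\xi_+^\perp$ and kernel
  $m^\perp\not\ni\xi_+$.

  Now $w^{\pm1}$ sends $\{x_3=0\}$ to $\{x_1=0\}$, and $a_{2t}$ contracts
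  compact subsets of $\{x_1\neq0\}$ to $\xi_+$. So for large $t$, all the
  maps
  \begin{equation}\label{eq:contractions}
    S=a_{2t}w^{\pm1}R,\qquad R\in\mathcal R,
  \end{equation}
  send $b$ into itself with Lipschitz constant at most $1/2$. The same
  argument in the dual plane gives a ball $b^*$ centered at $\xi_+^\perp$
  with the same property. Increasing $t$, we may also assume that
  \begin{equation}\label{eq:nbhd}
    a_tN_+\subset\{(x,\ell):x\in b\textrm{ or }\ell\in b^*\}.
  \end{equation}

  The letters of a reduced word $\gamma_n=g_1\cdots g_n$ have the form
  $g_i=w^{\epsilon_i}a_{-t}T_ia_tw^{-\epsilon_i}$, where $T_i\in\mathcal R$
  and the $\epsilon_i\in\{0,1\}$ alternate. Therefore
  \begin{equation}\label{eq:word}
    \gamma_n=(w^{\epsilon_1}a_{-t}T_1)\,S_2\cdots S_n\,(a_tw^{-\epsilon_n}),
  \end{equation}
  with each $S_i$ as in~\eqref{eq:contractions}.

  Let $f\in X\setminus\Omega$. The fixed flag of a unipotent generator of
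  $E_1$ or $E_2$ is a limit flag, as are its translates, so we may assume
  that $f$ is not in the bouquet of any of these. Since $f$ lies in no tile,
  the definition of $Z_1$ and $Z_2$ yields, letter by letter, an infinite
  reduced word such that $f\in\gamma_nw^{\epsilon_n}N_+$ for all $n$. The
  nested sets $S_2\cdots S_n(b)$ and $S_2\cdots S_n(b^*)$ shrink to a point
  and a line, which form the flag $f'=\lim S_2\cdots S_n(f_+)$.
  By~\eqref{eq:nbhd} and~\eqref{eq:word}, $f$ lies in the bouquet of
  $f''=w^{\epsilon_1}a_{-t}T_1f'$.

  Along the even integers, $\gamma_n$ contracts a fixed ball of $\RP^2$ to
  the point of $f''$. Any limit of $\gamma_n/\|\gamma_n\|$ along these
  integers therefore has rank one, with that point as its image. The same
  holds in the dual plane, so $f''$ is a limit flag. This proves that
  $\Omega_\Gamma\subset\Omega$.

  Finally, write $\sigma_1\geq\sigma_2\geq\sigma_3$ for the singular values
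  of $g\in G$. There is a constant $\kappa>0$, depending only on $b$, such
  that the Lipschitz constant of $g$ on $b$ is at least
  $\kappa\sigma_2/\sigma_1$. Indeed, for orthonormal vectors $x,v$, the
  derivative of $g$ at $[x]$ in the direction $v$ has norm
  $|gx\wedge gv|/|gx|^2$; we have $|gx|\leq\sigma_1$, and the bivectors
  $x\wedge v$ with $[x]\in b$ span $\Lambda^2\R^3$. When $p$ and $q$ are
  finite, the outer factors in~\eqref{eq:word} range over a finite set. So
  $\sigma_2/\sigma_1$ decays exponentially with word length on $\Gamma$,
  which characterizes Anosov subgroups of $SL(3,\R)$,
  see~\cite{klpmorse},~\cite{bps}.
\end{pf}

\subsection{Identification of the two halves}

Let $Y(p)=\langle R_p\rangle\backslash Z(p)$, oriented as a quotient of a
subset of $X$. We identify its boundary with $\Sigma=\partial V$ by means of
$a_t$.

\begin{thm}\label{thm:half}
  There is a sign $\eta=\pm1$, independent of $p$, with the following
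  property. For finite $p$, the oriented manifold $Y(p)$ is homeomorphic,
  relative to $\Sigma$, to the result of surgery on $V$ along the pushed-in
  curves $c_1,c_2,c_3$, with coefficients $\eta r_p$, $\eta r_p$,
  $-\eta r_p$. For $p=\infty$, it is homeomorphic to the complement of these
  curves in $V$. In both cases the longitudes have trivial holonomy, and the
  meridians have holonomy $R_p^{\pm1}$.
\end{thm}

\begin{pf}
  Write $R=R_p=Ju_\tau$. We first replace the boundary of $Z(p)$ by a
  surface adapted to the polygon $\Delta$. For $s>t$, let
  $$
  \Sigma^*=a_sP_1\ \cup\ \bigcup_{0\leq\theta\leq\tau}
  u_{-\theta}a_s(c_1\cup c_2\cup c_3)\ \cup\ u_{-\tau}a_sP_2.
  $$
  By~\eqref{eq:pages}, the three terms lie over $\{\re z\geq0\}$, over the
  horizontal segment from $ie^s$ to $-\tau+ie^s$, and over
  $\{\re z\leq-\tau\}$. So $\Sigma^*$ is an embedded surface, parametrized
  by $\Sigma$ with collars inserted along the $c_j$. It bounds the
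  neighborhood
  $$
  N^*=B_+\cup\big(P_1\times[s,\infty)\big)\cup\pi^{-1}(U)\cup
  u_{-\tau}\big(P_2\times[s,\infty)\big)
  $$
  of $B_+$, where $U$ is the vertical half-strip above that segment.

  The $u_\theta$ preserve $B_+$, so for large $s$ all the sets
  $u_{-\theta}a_sN_+$ with $0\leq\theta\leq\tau$ lie in the interior of
  $a_tN_+$. Letting the length of the segment go to zero then gives a
  homotopy, inside $\Sigma\times(t,\infty)$, from $\Sigma^*$ to a level
  surface. A closed incompressible surface in a product is parallel to the
  levels~\cite[\S3]{waldhausen}, and homotopic homeomorphisms of $\Sigma$
  are isotopic. Hence we may use $N^*$ instead of $a_tN_+$ in the definition
  of $Y(p)$, without changing the manifold or the parametrization of its
  boundary.\\

  \noindent{\bf The decomposition.}
  After removing the vertices of $\Delta$ (and $m$, if $p=\infty$), the disk
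  $\overline D$ is the union of $\Delta$ and the translates of the half-disk
  $\{\re z\geq0\}$. Over this half-disk lies $P_1\times\R$, which meets only
  two translates of $N^*$, namely $N^*$ and $RN^*$. Since
  \begin{equation}\label{eq:closing}
    R\,u_{-\tau}a_s=Ja_s=a_{-s}J,
  \end{equation}
  what remains of it is $P_1\times[-s,s]$. A point $v\in P_1$ of the
  boundary surface appears there as $(v,s)$, and a point $v\in P_2$ appears
  as $(Jv,-s)$.

  Over $\Delta$ there remain three copies of $PT\Delta^*$, one in each
  $O_j$, where $\Delta^*$ is obtained by truncating the vertices of $\Delta$
  along horocycles. Thus
  $$
  Y(p)=\big(P_1\times[-s,s]\big)\cup W_1\cup W_2\cup W_3,\qquad
  W_j\simeq\langle R\rangle\backslash PT\Delta^*,
  $$
  and $W_j$ is attached along $c_j\times[-s,s]$.

  For $v\in c_j$, follow the flow $a$ from $a_{-s}v$ to $a_sv$, and then the
  flow $u$ from $a_sv$ to $u_{-\tau}a_sv$. By~\eqref{eq:closing} and the
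  fact that $Jv=v$, this path projects to a loop in $\partial W_j$, with
  holonomy $R^{\pm1}$. These loops give a product structure
  $\partial W_j=c_j\times S^1$, and we write $\mu_j$ for the class of the
  second factor. If we replace each $W_j$ by $c_j\times D^2$, we recover $V$
  with the identification $\partial V=\Sigma$ fixed after
  Proposition~\ref{prop:curves}. The cores of these solid tori are the
  pushed-in curves, with meridians $\mu_j$ and longitudes $c_j$.

  If $p=\infty$, then $\langle R\rangle\backslash\Delta^*$ is a half-open
  annulus, so $W_j$ is a half-open thickened torus and we are done.\\

  \noindent{\bf The slopes.}
  Suppose $p$ is finite. On the solid torus $PT\Delta^*$, the map $R$
  rotates the central fiber by $2/p$ of its length. Since $p$ is odd, $W_j$
  is a solid torus, whose meridian $\nu_j$ is the image of a meridian
  $\tilde\nu$ of $PT\Delta^*$.

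  Take $v$ to be the vertical tangent line at $o=i$. The corresponding loop
  $\mu_j$ is covered $p$ times by the line field $\tilde\mu$ along
  $\partial\Delta^*$ that is tangent to the $p$ geodesic sides and normal to
  the $p$ horocyclic sides. With respect to a trivialization over
  $\Delta^*$, the tangent line to $\partial\Delta^*$ turns by $2\pi$, of
  which $p\pi$ is contributed by the $2p$ right angles. The field
  $\tilde\mu$ turns like the tangent line along each side, but does not turn
  at the corners. So it turns by $(2-p)\pi$, that is, by $2-p$ times the
  fiber. Projecting to $W_j$, we get
  $$
  \nu_j=p\,\mu_j+(p-2)\,c_j,
  $$
  where $\partial\Delta^*$ and the fiber are oriented counterclockwise. The
  surgery coefficient is therefore $\pm p/(p-2)$, and the sign depends only
  on whether the isomorphism $PTD\to O_j$ preserves orientation.

  These isomorphisms are equivariant, so we can compare them using the frame
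  given by a basis of the Lie algebra of $H$. Use the affine coordinates
  $\mathsf x=x_2/x_3$, $\mathsf y=x_1/x_3$, together with the slope
  $\mathsf s$ of the line. The conic is $\mathsf y=\mathsf x^2/2$, and a
  basis is
  $$
  \partial_{\mathsf x}+\mathsf x\partial_{\mathsf y}+\partial_{\mathsf s},\qquad
  \mathsf x\partial_{\mathsf x}+2\mathsf y\partial_{\mathsf y}+\mathsf s\partial_{\mathsf s},\qquad
  (\mathsf x^2-\mathsf y)\partial_{\mathsf x}+\mathsf{xy}\partial_{\mathsf y}
  +(\mathsf y-\mathsf{xs}+\mathsf s^2)\partial_{\mathsf s}.
  $$
  Along $\mathsf x=0$, its determinant is
  $2\mathsf y(2\mathsf y+\mathsf s^2)$. This is positive at
  $(0,1,0)\in O_1$ and at $(0,-1,0)\in O_2$, and negative at
  $(0,-1,2)\in O_3$. Hence the signs for $j=1,2$ agree, and the sign for
  $j=3$ is the opposite one.
\end{pf}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $t$ large. By Propositions~\ref{prop:klein} and~\ref{prop:limit}, the
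manifold at infinity of $\Gamma\simeq\Z/p*\Z/q$ is obtained by gluing $Y(p)$
to $Y(q)$ by the map $w:\Sigma\to\Sigma$. This map exchanges $c_j$ and
$d_j$. So it attaches the second copy of $V$ in such a way that the $c_j$
bound its meridian disks, and the $d_j$ are the curves pushed into it. That
copy is therefore the handlebody $V'$, and the six pushed-in curves form the
link $L$.

Since $w$ preserves the orientation of $X$, Theorem~\ref{thm:half} gives the
coefficients $\eta(r_p,r_p,-r_p)$ on $(c_1,c_2,c_3)$ and
$\eta(r_q,r_q,-r_q)$ on $(d_1,d_2,d_3)$. In the order~\eqref{eq:order}, this
is $\eta$ times the list~\eqref{eq:slopes}. Hence the manifold at infinity
is $M(p,q)$, which is hyperbolic by Theorem~\ref{thm:hyperbolic}. Part (1)
follows from Proposition~\ref{prop:limit}, and part (2) from the last
sentence of Theorem~\ref{thm:half}.\hfill$\Box$

\subsection{Proof of Corollary~\ref{cor:many}}

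(1) The slopes $r_p$ are pairwise distinct. By Thurston's Dehn surgery
theorem~\cite{thurstonnotes}, the volume of $M(p,p)$ is smaller than that of
$M(\infty,\infty)$, and converges to it as $p\to\infty$. This gives
infinitely many manifolds of bounded volume, whereas a commensurability
class contains only finitely many manifolds below any given
volume~\cite{borel}.

(2) Take $p=q=3$. The homomorphism $\Z/3*\Z/3\to\Z/3$ that is the identity
on both factors has a kernel which is free of rank two. So $\Gamma$ has free
subgroups of finite index of every rank $k\geq2$. They are Anosov and have
the same limit flags as $\Gamma$, hence their manifolds at infinity are
finite covers of $M(3,3)$. The Anosov condition is open, and the
homeomorphism type of the quotient of the domain of discontinuity is locally
constant~\cite{gw}.\hfill$\Box$

\end{document}
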